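\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newcommand{\bg}{\mathbf g}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\bM}{\mathbb M}
\newcommand{\sC}{\mathsf C}
\newcommand{\sH}{\mathsf H}
\newcommand{\sR}{\mathscr R}
\newcommand{\sP}{\mathscr P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\area}{\operatorname{area}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\genus}{\operatorname{genus}}
\newcommand{\x}{\times}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
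\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{oqn}[thm]{Question}

\title{Minimal surfaces of every genus in every Riemannian 3-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Riemannian 3-sphere contains, for every $g\geq1$, an embedded minimal surface of genus $g$, with area bounded independently of $g$. No curvature or genericity assumption is made.

The main tool is a comparison theorem which isolates the topology that stable minimal surfaces, taken with multiplicity, contribute to the space of genus $g$ surfaces.
\end{abstract}
\maketitle

\section{Introduction}

Minimal surfaces are the critical points of area. One therefore expects the topology of spaces of embedded surfaces to force the existence of minimal surfaces of a given genus, whatever the ambient metric. In genus zero this is the theorem of Simon and Smith \cite{Smi82,CD03}: every Riemannian 3-sphere contains an embedded minimal sphere. Wang--Zhou found four such spheres when the metric is bumpy or has positive Ricci curvature \cite{WZ23}, and recently two for an arbitrary metric \cite{WZ26}.

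In positive genus, the model is Lawson's construction of minimal surfaces of every genus in the round sphere \cite{Law70}. Assuming positive Ricci curvature, White found a minimal torus \cite{Whi89}, Chu--Li found five \cite{CL24} (see also \cite{LW24}), and Chu--Li--Wang found four surfaces of genus two \cite{CLW26}. Under the same assumption, Chu \cite{Chu25} obtained every genus, using the min-max theorem of \cite{CLW25}, and raised the corresponding counting problem without the curvature assumption. For generic metrics, Chu--Stern \cite{CS25} produced sequences of unbounded genus by gluing.

The role of positive Ricci curvature is to rule out stable minimal surfaces. Parallel copies of a stable surface, joined by tiny necks, are almost critical and can have large genus. A min-max sequence of this form loses its genus in the limit. If the stable surface is degenerate, then perturbing the metric does not help, since the minimal surfaces of the perturbed metrics may collapse in the same way. Such multiplicity does occur, even in nonnegative Ricci curvature \cite{WZ22}. Our main theorem says that the assumption is nevertheless unnecessary.

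\begin{thm}\label{thm:main}
For every smooth Riemannian metric $\bg$ on $S^3$ there is a constant $C$ such that, for every $g\geq1$, $(S^3,\bg)$ contains a connected, closed, embedded minimal surface of genus $g$ and area at most $C$.
\end{thm}

One kind of stable sphere needs separate treatment, and for it we prove more. A stable minimal surface is a leaf of a canonical local foliation by surfaces of constant mean curvature. We call it a \emph{ridge} if it is a local maximum for the area of the leaves; see \S\ref{sect:stable} for the precise definition. For example, a stable surface with an expanding neighborhood in the sense of \cite{Son23} is a ridge.

\begin{thm}\label{thm:ridge}
Suppose that $(S^3,\bg)$ contains a stable minimal sphere of area $A$ which is a ridge. For every $\eta>0$ there is $N_0$ such that, for all integers $N\geq N_0$ and $g\geq1$, there is a connected, closed, embedded minimal surface of genus $g$ whose area is within $\eta$ of $NA$. In particular, there are infinitely many of each positive genus.
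\end{thm}

\subsection{Further directions}
Our constant $C$ depends on the geometry near the stable spheres, whereas the bound in \cite{Chu25} is twice the first Simon--Smith width.

\begin{oqn}
Is there a bound in Theorem \ref{thm:main} that depends only on that width?
\end{oqn}

The behavior of $N_0$ in our proof suggests that there is not. It would also be interesting to know whether the ridge condition in Theorem \ref{thm:ridge} is needed.

\begin{oqn}
Does every stable minimal sphere in $(S^3,\bg)$ force infinitely many embedded minimal surfaces of each genus?
\end{oqn}

\subsection{Sketch of proofs}
We filter the space of parametrized genus $g$ surfaces by area. Short loops may be pinched to points. A sphere that pinches off is discarded, and so is the whole surface once a non-contractible loop is pinched. With these rules, homology can change at only two kinds of critical points: minimal surfaces of genus $g$, and stable surfaces with multiplicity. Suppose there are none of the first kind. We work relative to surfaces confined to suitable mean convex regions. The comparison theorem (Theorem \ref{thm:comparison}) then says that all the homology comes from thin shells around finitely many stable surfaces.

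\subsubsection{Theorem \ref{thm:ridge}}
Join $N-1$ leaves near the ridge by necks to form a sphere. Intersect it with one more leaf, and desingularize the circle of intersection. This gives a cycle of genus $g$ surfaces with $N$ sheets. A linking argument shows that it is non-trivial in a thin shell. By the comparison theorem it stays non-trivial in $S^3$, up to area $NA+\eta$. However, the sheets can be spread out until one of them falls off the ridge, at a cost of order $1/N$. For large $N$ this is a contradiction.

\subsubsection{Theorem \ref{thm:main}}
We may now assume that no sphere is a ridge. We use a version of the $(2g+3)$-parameter family of \cite{Chu25}, and attach to it a non-zero invariant in the homology of the curve complex. The invariant records that the points at which the whole genus concentrates sweep out $S^3$. It therefore vanishes on every class that comes from a shell. It also makes sense relative to surfaces that are homologically essential in a mean convex region, because the genus of such a surface cannot concentrate at a point. This disposes of the stable surfaces of positive genus.

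\medskip
Several ingredients come from earlier work. The desingularization of two spheres by a trigonometric polynomial is from \cite{Chu25}. Pinching short loops near a minimal surface of lower genus, with the help of a fine triangulation and the local min-max theorem, is from \cite{CL24,CLW25}. Families of many parallel spheres joined by necks were used in genus zero in \cite{WZ26}. Sorting degenerate stable surfaces by their local foliations follows \cite{Son23}.

\subsection{Organization}
In \S\ref{sect:prelim} we set up the homology groups and state the comparison theorem. Theorems \ref{thm:ridge} and \ref{thm:main} are proved in \S\ref{sect:ridge} and \S\ref{sect:main}, with two steps postponed. The linking argument is in \S\ref{sect:link}, and the comparison theorem is proved in \S\ref{sect:comparison}.

\section{Preliminaries}\label{sect:prelim}

Fix $g\geq1$. Homology has $\Z_2$-coefficients unless stated otherwise. Minimal surfaces are closed, connected and embedded. A \emph{mean convex region} is an open subset of $S^3$ with smooth boundary whose mean curvature vector points strictly inward.

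Let $\cW$ be the set of varifolds $\sum m_i\Gamma_i$, where the $\Gamma_i$ are disjoint minimal surfaces, the $m_i$ are positive integers, and $\sum m_i\genus(\Gamma_i)\leq g$. Let $\cW_L$ consist of those of mass $L$. We use the standard compactness theorem \cite{CS85,Whi87}: minimal surfaces of bounded area and genus at most $g$, in converging metrics, subconverge to some $m\Gamma\in\cW$. The convergence holds in Hausdorff distance, and is smooth away from finitely many points. It is smooth everywhere if $m=1$, and $\Gamma$ is stable if $m\geq2$.

\subsection{Surfaces with cuts}
Let $S$ be a closed oriented surface of genus $g$, with a fixed metric of constant curvature. A \emph{cut} is a finite piecewise geodesic graph $G\subset S$. It is \emph{essential} if it contains a non-contractible loop, and then we put $P_G=\emptyset$. Otherwise $P_G$ is the unique component of $S\setminus G$ of genus $g$. In that case each component of $S\setminus P_G$ lies in a disc and has connected frontier.

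\begin{defn}
A \emph{cut surface} is a cut $G$ together with a smooth map $u:S\to S^3$ such that, for some finite set $Q\supset u(G)$, the map $u$ embeds $u^{-1}(S^3\setminus Q)$. Its \emph{body} is $u(\overline{P_G})$.

A \emph{family} over a finite simplicial complex $X$ assigns a cut surface $(u_x,G_x)$ to each $x\in X$. We require that $u_x$ is continuous in $C^\infty$, that $G_x$ is constant on open simplices, and that the cut over a simplex contains the cuts over its faces.
\end{defn}

The area, varifold and mod 2 cycle of a cut surface are those of its body. If the body is non-empty, we write $\bar u:S\to S^3$ for the continuous map that equals $u$ on $P_G$ and is constant on each component of $S\setminus P_G$. In a family, the bodies near a parameter $x$ are parts of the continuously varying surfaces $u_y(\overline{P_{G_x}})$. So area is upper semicontinuous. A \emph{deformation} is a family over $X\x[0,1]$. We subdivide parameter spaces freely.

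\begin{lem}\label{lem:cut}
Consider a family with $\dim X\leq d$, and a compact set $Y\subset X$. For each $x\in Y$ let $G'_x$ be a cut whose image under $u_x$ has length less than a small number $\rho$. Then there is a deformation, constant outside a given neighborhood of $Y$, such that:
\begin{itemize}
\item It composes the maps $u_x$ with $(1+C\rho)$-Lipschitz maps that move points by at most $C\rho$, and then enlarges the cuts. Here $C=C(\bg,d)$.
\item The final cut at each $y\in Y$ contains $G_x\cup G'_x$, for some $x\in Y$ as close to $y$ as we wish.
\end{itemize}
\end{lem}
\begin{proof}
A ball of small radius $s$ can be collapsed to its center by a smooth radial map. The map can be taken $(1+Cs)$-Lipschitz, moving points by at most $Cs$, and a diffeomorphism off the ball. It is joined to the identity through diffeomorphisms with the same bounds.

Cover the components of $u_x(G'_x)$ by open balls of total radius at most $2\rho$. The same balls cover $u_y(G'_x)$ for $y$ near $x$. Choose finitely many cut-off functions on $X$ supported in such neighborhoods, so that at most $d+1$ are non-zero at any point and one of them equals 1 near each point of $Y$. Perform the corresponding collapses in a fixed order, each up to the time given by its cut-off. At each step, move the center by the preceding maps and double the radius. The total radius involved is $O(\rho)$, which gives the bounds. Finally subdivide, and add $G'_x$ to the cut over the open stars on which its cut-off equals 1.
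\end{proof}

\subsection{The comparison theorem}
A \emph{trap} is a pair $(U,\phi)$, where $U$ is a mean convex region and $\phi$ belongs to $H^0(U;\Q)$ or $H^1(U;\Q)$. It \emph{traps} a minimal surface $\Gamma$ if $\Gamma\subset U$ and $\phi|_\Gamma\neq0$. It traps a cut surface with non-empty body if the body lies in $U$ and $\bar u^*\phi\neq0$. For $\phi=1\in H^0$ the second condition is vacuous.

\begin{defn}
A \emph{setting} $\bM=(\bg,M,\sR)$ consists of a metric on $S^3$, a set $M$ which is $S^3$ or a mean convex region, and a finite set $\sR$ of traps. All the boundaries are required to be in general position.

Let $\sC^b$ be the chain complex generated by the families over standard simplices with bodies in $M$ and area less than $b$. Let $\sC^0$ be generated by those whose bodies are all empty. Call a generator \emph{trapped} if a single member of $\sR$ traps all its non-empty members. For $0\leq a<b$, define $\sH^{a,b}_*(\bM)$ as the homology of $\sC^b$ modulo $\sC^a$ and the trapped generators.
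\end{defn}

A varifold $m\Gamma\in\cW$ with connected support is \emph{relevant} if $\Gamma$ has genus $g$, or if $\Gamma$ is stable and $m\geq2$. A minimal surface is an \emph{inflection} if it is a leaf of a foliated shell $\Gamma\x[-1,1]$ whose leaves have mean curvature $H\geq0$, with $H>0$ on the two boundary leaves. By the maximum principle, every minimal surface in such a shell is a leaf.

\begin{thm}\label{thm:comparison}
Let $\bM=(\bg,M,\sR)$ and $\bM_j=(\bg_j,M_j,\sR_j)$, $j=1,\dots,q$, be settings with $\bg_j\geq\bg$, $M_j\subset M$ and $\sR_j\subset\sR$. Let $0\leq a<b$. Let $\cO_j$ be the set of $\bg_j$-minimal surfaces in $M_j$ of genus at most $g$ and area at most $b$ that are not trapped by $\sR_j$. Suppose that:
\begin{enumerate}
\item $\bg_j=\bg$ near each member of $\cO_j$, no member of $\cO_j$ is trapped by $\sR$, and no surface belongs to two of the sets $\cO_j$.
\item If $m\Gamma$ is relevant for $\bg$, has mass in $[a,b]$ and lies in $M$, then $\Gamma$ is trapped by $\sR$, or is an inflection, or belongs to some $\cO_j$.
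\end{enumerate}
Then inclusion induces an isomorphism $\bigoplus_j\sH_*^{a,b}(\bM_j)\to\sH_*^{a,b}(\bM)$. If $q=0$, this means that $\sH_*^{a,b}(\bM)=0$.
\end{thm}

We postpone the proof to \S\ref{sect:comparison}.

\subsection{Stable minimal surfaces}\label{sect:stable}
By Schoen's curvature estimate, the stable minimal surfaces of bounded area in $(S^3,\bg)$ form a smoothly compact set. Let $\Sigma$ be one of them. The implicit function theorem gives a foliation of a neighborhood by surfaces $\Sigma_t$ of constant mean curvature $H(t)$, with $\Sigma_0=\Sigma$. Every minimal surface smoothly close to $\Sigma$ is a leaf (see \cite{BBN10}, \cite[Lemma 11]{Son23}). Put $A(t)=\area(\Sigma_t)$. Then $A'$ and $H$ have the same sign, and a minimal leaf is stable exactly when $H'(t)\geq0$.

Continue the foliation as long as the leaves stay minimal. By compactness, and because leaves separate $S^3$, this produces a maximal interval $[t_-,t_+]$ of minimal leaves, possibly a point. We call it the \emph{band} of $\Sigma$. The foliation extends past both of its ends. We use product coordinates in which the lines $\{p\}\x\R$ are orthogonal to the leaves.

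\begin{defn}
The stable surface $\Sigma$, or its band, is a \emph{ridge} if $A(t)\leq A(0)$ for all $t$ near $[t_-,t_+]$.
\end{defn}

Let $\Sigma$ be a ridge, and put $s=\dist(t,[t_-,t_+])$. Then $H=O(s^2)$. For small $r>0$ define
$$M_r=\{s<3r\},\qquad \bg_r=\exp\big(Kr^3\zeta(s/r)\big)\,\bg .$$
Here $\zeta\geq0$ is a fixed function supported in $(2,4)$ with $\zeta'(3)=1$. The constant $K$, independent of $r$, is chosen so that $M_r$ is mean convex for $\bg_r$. The leaves in $M_r$ have mean curvature $O(r^2)$ for $\bg_r$, and $\bg_r\to\bg$ in $C^{2,\alpha}$.

On each side of the band there is a leaf with $s<r$ whose mean curvature vector points away from the band. Let $U_\pm$ be the far sides of these two leaves in $S^3$. They are disjoint mean convex regions, which we call the \emph{ends}. We perturb them slightly whenever general position is needed.

\begin{lem}\label{lem:thin}
Given $b$, the following holds for small $r$. Every $\bg_r$-minimal surface $\Gamma\subset M_r$ of area at most $b$ lies in $U_+$, in $U_-$, or in $\{s<2r\}$.
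\end{lem}
\begin{proof}
Apply the first variation formula to the field $(t-t_+)_+\partial_t$. Where $t>t_+$, its divergence along $\Gamma$ is at least $c|\nabla^\Gamma t|^2-Cr^3$. Hence $\int_{\Gamma\cap\{t>t_+\}}|\nabla^\Gamma t|^2\leq Cr^3$.

Suppose $\Gamma$ crosses $\{r<t-t_+<2r\}$. For an interval $I$, write $v(I)=\area(\Gamma\cap\{t\in I\})$. In this range we can choose $I$ of length $cr$ with $v(I)$ small enough for the Michael--Simon inequality \cite{MS73} to hold there without lower order terms. If $I'$ is the middle third of $I$, that inequality gives
$$v(I')\leq Cr^{-2}\Big(\int_{\Gamma\cap\{t\in I\}}|\nabla^\Gamma t|\Big)^2\leq Cr\,v(I).$$
After three such steps we have an interval of length $c'r$ with $v\leq Cr^3$. But the monotonicity formula gives $v\geq c''r^2$. So $\Gamma$ does not cross this range. The other side is symmetric.
\end{proof}

By compactness and the maximum principle, such surfaces of genus at most $g$ subconverge to a multiple of a leaf of the band as $r\to0$.

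We use two collections of traps.
\begin{itemize}
\item \emph{Type I}: all $(U,\phi)$ with $\phi\in H^1(U;\Q)$.
\item \emph{Type II}, for a fixed ridge $\Sigma$: all $(U,1)$ with $\Sigma\not\subset U$.
\end{itemize}
A \emph{model} of a ridge is the setting $(\bg_r,M_r,\{(U_\pm,\phi_\pm)\})$. In type II we take $\phi_\pm=1$. In type I the ridge has positive genus, and $\phi_\pm$ is any non-zero class. By Mayer--Vietoris, such a class is non-zero on $\partial U_\pm$.

\begin{lem}\label{lem:traps}
Fix $b$ and a type. For all small $r$, there are a finite set $\sR$ of traps of that type and models $\bM_j$ of finitely many ridges with the following properties.
\begin{itemize}
\item Condition (1) of Theorem \ref{thm:comparison} holds for $\bM=(\bg,S^3,\sR)$.
\item Every stable surface of area at most $b$ and genus at most $g$ is trapped by $\sR$ or belongs to some $\cO_j$. In type I, spheres are excepted.
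\item In type II, $\bM_1$ is the model of $\Sigma$.
\end{itemize}
\end{lem}
\begin{proof}
Call one of the stable surfaces in question \emph{free} if no trap of the given type traps it. We first show that a free surface $\Sigma'$ is a ridge whose ends are traps of that type.

In type II, a minimal surface disjoint from the band of $\Sigma$ lies in one of the ends of $\Sigma$, so it is not free. By the maximum principle, a minimal surface that meets the band is a leaf of it or crosses $\Sigma$. So we may assume that the leaves near the band of $\Sigma'$ cross $\Sigma$, and then neither side of such a leaf contains $\Sigma$. Thus, in both types, the mean convex side of each non-minimal leaf near the band of $\Sigma'$ gives a trap. Since $\Sigma'$ is free, that side never contains $\Sigma'$. Hence $\Sigma'$ is a ridge.

The minimal leaves near a free band, but not in it, lie in its ends when $r$ is small. By compactness there are therefore finitely many free bands. Fix $r_0$ and the corresponding ends. Using compactness again, add finitely many traps so as to trap all the stable surfaces in question, other than leaves between those ends. For $r\ll r_0$, add the ends of the models with parameter $r$. This defines $\sR$.

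By Lemma \ref{lem:thin} and the remark after it, the members of $\cO_j$ lie in $\{s<2r\}$ and converge to the $j$-th band as $r\to0$. So for small $r$ they are not trapped by any of the fixed traps. If they were trapped by the ends of another band as $r\to0$, the same would hold for their limit, which is free. This proves (1).
\end{proof}

\subsection{Desingularizing two spheres}\label{sect:desing}
We recall the construction of \cite{Chu25}, using roots rather than coefficients as parameters. Let two smooth spheres $\{f_1=0\}$ and $\{f_2=0\}$ meet transversally in a single circle, with angle coordinate $\alpha$. For small $\epsilon>0$ put
$$\Delta=\Big\{(l_0,\dots,l_{2g+1}):\ l_j\geq\epsilon,\ \textstyle\sum l_j=2\pi\Big\},\qquad \alpha_j=l_0+\dots+l_{j-1}.$$
Let $\chi$ be a cut-off function equal to 1 near the circle. For $\mu>0$ sufficiently small, the equation
$$f_1f_2=\mu\,\chi\prod_{j=0}^{2g+1}\sin\frac{\alpha-\alpha_j}{2}$$
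defines a smooth surface of genus $g$. As $\mu\to0$, its area tends to the total area of the two spheres. Over the arc $[\alpha_j,\alpha_{j+1}]$ it contains the loop $c_j$ given by $|f_1|=|f_2|$, of length $O(l_j)$. Cyclically consecutive loops $c_j$ cross once, and the others are disjoint. Our parameter spaces will be balls, so we can parametrize these surfaces by $S$ in such a way that each $c_j$ is a fixed cut.

\section{Proof of Theorem \ref{thm:ridge}}\label{sect:ridge}

\subsection{A family with $N$ sheets}
Let $\Sigma$ be a stable minimal sphere of area $A$. Scale $t$ so that its foliation includes $[-1,1]$, with the band in the interior. Identify $\Sigma$ with the unit sphere so that its area form is a constant multiple of the round one.

Fix $N\geq3$. Given a height $z\in[-1,1]$ and a spread $\tau\in[0,1]$, take the $N-1$ leaves at the heights
$$t_k=\min\Big\{1,\ z+2\tau\frac{k-1}{N-2}\Big\}+k\epsilon,\qquad k=1,\dots,N-1.$$
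For $k\leq N-2$, remove from the $k$-th and $(k+1)$-st leaves the round disc of radius $\rho_k\in[\epsilon,1/2]$ about the north pole if $k$ is odd, and about the south pole if $k$ is even. Join the two boundary circles by a vertical neck. After a small perturbation, the result is a smooth sphere of revolution, along whose profile curve $t$ is strictly increasing.

Let $y$ be a point of the profile, at distance at least $\epsilon$ from its endpoints. The leaf through $y$ meets this sphere transversally in one circle. Desingularize as in \S\ref{sect:desing}, with $\alpha$ the longitude. The parameters $(y,\rho,l)$ range over a ball $Y$ of dimension $N+2g$, and we obtain smooth genus $g$ surfaces over $Y\x[-1,1]\x[0,1]$. Up to an error that tends to zero with $\epsilon$, the area is at most the total area of the $N$ leaves plus
\begin{equation}\label{eq:area}
-2c\sum\rho_k^2+C\sum\rho_k(t_{k+1}-t_k)\ \leq\ -c\sum\rho_k^2+C'\tau^2/N .
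\end{equation}
The positive constants here do not depend on $N$ or $g$.

Consider the faces of $Y$. Where $l_j=\epsilon$, or where $y$ is at an end of its range, some $c_j$ has length $O(\epsilon)$. Where $\rho_k=\epsilon$, either the same is true, or a loop of length $O(\epsilon)$ around the $k$-th neck cuts off at least one leaf. We apply Lemma \ref{lem:cut} to these loops. On the remaining faces some $\rho_k=1/2$. So on all of $\partial Y$ the area now drops by a definite amount.

Let $\mathfrak a_z$ be the resulting chain over $Y\x\{z\}\x\{0\}$. Define the \emph{mean multiplicity} of a cut surface in the shell to be the average, over $p\in\Sigma$, of the number of points of its body on the line $\{p\}\x\R$.

\begin{prop}\label{prop:link}
Given $N\geq3$ and $\eta'>0$, there is $\delta>0$ such that the following holds for small $\epsilon$ and all $z$. Modulo chains of mean multiplicity less than $N-\eta'$, the chain $\mathfrak a_z$ is not the boundary of any chain with bodies in the shell and mean multiplicity less than $N+\delta$.
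\end{prop}

The proof is in \S\ref{sect:link}. Fix $\eta<\min\{c/8,A/4\}$. Take the $\delta$ given by $\eta'=\eta/2A$, and assume $\delta A<\eta$. Put $a=NA-\eta$ and $b'=NA+\delta A/2$.

\begin{cor}\label{cor:link}
Let $\bM'$ be a setting whose region is a shell of leaves, and whose traps are two disjoint regions $(U_\pm,1)$ containing leaves $\Sigma_{z_\pm}$ of the shell. Suppose that the shell lies in a sufficiently small neighborhood of the band, and that the metric is sufficiently $C^0$-close to $\bg$. Then, for small $\epsilon$, the chain $\mathfrak b$ over $Y\x[z_-,z_+]\x\{0\}$ is non-zero in $\sH_*^{a,b'}(\bM')$.
\end{cor}
\begin{proof}
The leaves of the shell have area close to $A$, so $\mathfrak b$ is a relative cycle. Suppose it is trivial. Taking boundaries, we find that $\mathfrak a_{z_+}+\mathfrak a_{z_-}$ bounds a trapped chain in $\sC^{b'}$ modulo $\sC^a$. As $U_\pm$ are disjoint, $\mathfrak a_{z_+}$ alone bounds such a chain. Projection to $\Sigma$ preserves the area of the leaves of the band. So on our shell it multiplies areas by a factor at most slightly more than 1. This contradicts Proposition \ref{prop:link}.
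\end{proof}

\subsection{Spreading the sheets}
Now let $\Sigma$ be a ridge. We can arrange that $A(t)\leq A$ near $[-1,1]$ and, after decreasing $\eta$, that $A(\pm1)\leq A-2\eta$. Choose $N_0\geq3$ with $C'/N_0<\eta$. Let $N\geq N_0$, and put $b=NA+\eta$. Suppose that no minimal surface of genus $g$ has area in $[a,b]$.

Take $\sR$ and $\bM_j$ from Lemma \ref{lem:traps}, in type II and with $r$ small. Theorem \ref{thm:comparison} shows that $\sH_*^{a,b}(\bM_1)\to\sH_*^{a,b}(\bM)$ is injective.

Every untrapped relevant varifold of $\bM_1$ with mass in $[a,b]$ is a multiple of a leaf. The area of that leaf tends to $A$ as $r\to0$, so the mass does not lie in $[b',b]$. By Theorem \ref{thm:comparison} with $q=0$, we have $\sH_*^{b',b}(\bM_1)=0$. Hence $\sH_*^{a,b'}(\bM_1)\cong\sH_*^{a,b}(\bM_1)$. By Corollary \ref{cor:link} with $z_\pm=t_\pm\pm2r$, the chain $\mathfrak b$ is non-zero in $\sH_*^{a,b}(\bM)$.

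On the other hand, consider the whole chain over $Y\x[-1,1]\x[0,1]$. By \eqref{eq:area} its area is less than $b$. Over $\partial Y$ its area is less than $a$. The same holds where $z=\pm1$ or $\tau=1$, since one of the leaves is then within $N\epsilon$ of height $\pm1$. The remaining face $\tau=0$ consists of $\mathfrak b$ and of surfaces in $U_\pm$. So $\mathfrak b$ is zero in $\sH_*^{a,b}(\bM)$. This contradiction proves Theorem \ref{thm:ridge}. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sect:main}

\subsection{Reduction to simple bands of spheres}
By Theorem \ref{thm:ridge}, we may assume that no stable sphere is a ridge.

Suppose that, for some band of stable spheres of area $A$, the function $A'(t)$ changes sign infinitely often as $t$ approaches one end of the band. Then arbitrarily close to that end there is a mean convex shell $M$ of leaves, containing a leaf at which $A(t)$ attains its maximum over an interval and exceeds its values at the endpoints. That leaf is not a ridge. So it is unstable, and it is an isolated zero of $H$. Let $U_\pm$ be the far sides of two leaves just above and below it, and let $\bM'=(\bg,M,\{(U_\pm,1)\})$.

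If $M$ is thin enough, every stable surface in $M$ of area at most $4A$ is a leaf, and so is trapped. By Corollary \ref{cor:link} with $N=3$, we have $\sH_*^{a,b'}(\bM')\neq0$. By Theorem \ref{thm:comparison} with $q=0$, there is a minimal surface of genus $g$ and area at most $4A$. This proves Theorem \ref{thm:main} in this case.

We may therefore assume that $A(t)$ is monotone on each side of every band of stable spheres. Such a band either consists of inflections or is a local minimum of $A(t)$. In the second case we call it a \emph{valley}. The minimal leaves near a band, but not in it, are inflections. So there are finitely many valleys of bounded area. Each lies in a thin mean convex shell in which, by the maximum principle, every minimal surface is a leaf.

\subsection{An invariant in the curve complex}
Let $\cC$ be the curve complex of $S$. For $g=1$ this is the discrete set of slopes. Call an essential cut $G$ \emph{filling} if all boundary curves of a regular neighborhood are contractible. Then exactly one component of $G$ carries $\pi_1(S)$. For a cut surface with a filling cut, the image of this component is a point, which we call the \emph{position}. If $G$ is essential but not filling, the non-contractible boundary curves span a simplex of $\cC$. Let $\mathbf c(G)$ be its barycenter. Nested cuts have disjoint boundary curves, so their barycenters lie in a common simplex.

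Now take a family all of whose cuts are essential. It defines a map from its parameter space to the join $S^3*\cC$, as follows. Write $x=\sum\lambda_\sigma b_\sigma$ in the barycentric subdivision, where $b_\sigma$ is the barycenter of the simplex $\sigma$. Give the weight $\lambda_\sigma$ to $\mathbf c(G_\sigma)$ if $G_\sigma$ is not filling, and to the position of $(u_x,G_x)$ if it is.

Let $\bM=(\bg,S^3,\sR)$, with traps of type I. Suppose a generator has a non-empty trapped member $u$. Then it has no filling cut. Otherwise the cut over its interior would be filling, $\bar u$ would be constant on a graph carrying $H_1(S)$, and $\bar u^*\phi$ would vanish.

Given a cycle of $\sH^{0,b}_{2g+3}(\bM)$, consider the part of its boundary that lies in $\sC^0$. By the last paragraph, the boundary of this part involves no filling cuts. So it defines a class in
$$H_{2g+2}(S^3*\cC,\cC)\cong\bigoplus_i H_i(S^3)\otimes\widetilde H_{2g+1-i}(\cC).$$
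Boundaries, trapped generators and generators of $\sC^0$ contribute zero. Taking the component $i=3$, we obtain a homomorphism
$$\Xi:\sH^{0,b}_{2g+3}(\bM)\to\widetilde H_{2g-2}(\cC).$$

\begin{lem}\label{lem:vanish}
$\Xi$ vanishes on every cycle whose bodies avoid some open set.
\end{lem}
\begin{proof}
Subdivide finely, and discard the simplices all of whose bodies are empty. Each remaining simplex has a member with non-empty $P_G$. A graph carrying $\pi_1(S)$ meets $P_G$. So all positions over the simplex are close to the body of that member. Hence the positions miss a point of $S^3$, and the component $i=3$ vanishes.
\end{proof}

The non-empty proper subsets $J\subset\{1,\dots,2g\}$, ordered by inclusion, form a $(2g-2)$-sphere.

\begin{lem}\label{lem:sphere}
The map $J\mapsto\mathbf c(\bigcup_{j\in J}c_j)$ represents a non-zero class in $\widetilde H_{2g-2}(\cC)$.
\end{lem}
\begin{proof}
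This is the sphere studied by Broaddus \cite{Bro12}. Here is a short proof with $\Z_2$-coefficients. For $g=1$ it consists of two distinct points. For $g\geq2$ it lies in the fixed set of the hyperelliptic involution that preserves the curves $c_j$. By \cite{BH73}, this fixed set is the curve complex of the sphere with $2g+2$ punctures, which has dimension $2g-2$. There our cycle is the fundamental cycle of the boundary of the dual associahedron, spanned by the curves around consecutive punctures. It is a non-zero cycle of top dimension, so it is non-zero in homology. By \cite{Har86}, $\cC$ has no homology above degree $2g-2$. The Smith exact sequence then shows that the homology of the fixed set injects into that of $\cC$ in degree $2g-2$.
\end{proof}

\subsection{A $(2g+3)$-parameter family}
Let $B\subset\R^2$ be the disc of radius $1-\epsilon$. For $(w,l)\in B\x\Delta$, desingularize the spheres $\{x_1=w_1\}$ and $\{x_2=w_2\}$ in $S^3\subset\R^4$, with $\alpha=\arg(x_3+ix_4)$. The $\bg$-areas are less than a constant $\Lambda$ that does not depend on $g$. Using Lemma \ref{lem:cut}, cut along $c_j$ where $l_j<2\epsilon$ or $|w|>1-2\epsilon$. For small $\epsilon$ this gives a class $\mathfrak c\in\sH^{0,\Lambda}_{2g+3}(\bM)$, for any set of traps of type I.

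\begin{lem}\label{lem:nonzero}
$\Xi(\mathfrak c)\neq0$.
\end{lem}
\begin{proof}
By excision, we may compute $\Xi(\mathfrak c)$ over a neighborhood of the point of $S^3$ with $x_1=x_2=0$ and $\alpha=\pi$. A union of loops $c_j$ is filling exactly when it contains $2g$ cyclically consecutive ones. Every such block other than $c_1,\dots,c_{2g}$ includes $c_0$ or $c_{2g+1}$, so its position has $\alpha$ near $0$.

The part of $\partial(B\x\Delta)$ that matters is thus a product of two factors. The first is a 3-ball with coordinates $(w,\alpha_1)$, on which the position has degree one. The second is the $(2g-1)$-ball
$$\big\{(l_1,\dots,l_{2g})\in[\epsilon,3\epsilon]^{2g}:\ \min l_j=\epsilon\big\}.$$
On its boundary, $\{j:l_j<2\epsilon\}$ runs once over the sphere of non-empty proper subsets. So $\Xi(\mathfrak c)$ is the class of Lemma \ref{lem:sphere}.
\end{proof}

\subsection{Applying Theorem \ref{thm:comparison}}
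Suppose there is no minimal surface of genus $g$ and area at most $\Lambda$. Take $\sR$ and the models from Lemma \ref{lem:traps}, in type I and with $b=\Lambda$. For each valley of area at most $\Lambda$, add the setting given by $\bg$, a thin shell around the valley, and no traps. Traps of type I do not trap spheres, so condition (1) of Theorem \ref{thm:comparison} still holds. Condition (2) holds because the remaining stable spheres are inflections.

Hence $\mathfrak c$ is a sum of classes, each represented by a cycle with bodies in a shell. By Lemma \ref{lem:vanish}, $\Xi(\mathfrak c)=0$. This contradicts Lemma \ref{lem:nonzero} and proves Theorem \ref{thm:main}. \qed

\section{Proof of Proposition \ref{prop:link}}\label{sect:link}

We define a mod 2 intersection number, which counts surfaces with $N$ sheets whose necks have prescribed sizes and relative positions.

Let $\ell>0$ be small, and put $\ell'=100g\ell$ and $\delta=\ell^2$. The notations $O(\cdot)$ and $o(\cdot)$ refer to $\ell\to0$ with $N$ and $g$ fixed, and we take $\epsilon\ll\ell^2$. On $\Sigma$ we use the round distance, and the round measure normalized to total mass 1. All cut surfaces in this section have bodies in the shell and mean multiplicity less than $N+\delta$.

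\subsection{Admissible surfaces}
Take a cut surface with non-empty body, and let $\pi:S\to\Sigma$ be $\bar u$ followed by the projection. Over almost every point of $\Sigma$ there are finitely many points of $S$, which we order by height. For a region $E\subset S$, define:
\begin{itemize}
\item $\theta(E)$, the average number of points of $E$ over a point of $\Sigma$;
\item $\size(E)$, the least total diameter of $g+2$ discs covering $\pi(\partial E)$;
\item $e_k(E)$, the measure of the set of points of $\Sigma$ where the following fails: there are exactly $N$ points above, the first $k$ lie outside $E$, and the $(k+1)$-st lies in $E$.
\end{itemize}
For $2\leq k\leq N-1$, put
$$\ell_k=\inf_E\big(\size(E)+100N\ell'\,e_k(E)\big).$$

A \emph{neck system} is a subsurface $E_1$ with $e_1(E_1)<1/10$, bounded by curves $\gamma_0,\dots,\gamma_g$, such that $\gamma_i$ is homologous to $c_{2i}$, each $\pi(\gamma_i)$ has diameter less than $3\ell$, and these images are more than $1/g$ apart. Both $E_1$ and its complement are then connected and planar. We call them the \emph{halves}. Choose $p_i\in\pi(\gamma_i)$. Let $s_i$ be the infimum of the diameter of $\pi(\gamma)$, over simple loops $\gamma$ homologous to $\gamma_i$ whose image lies within $1/(4g)$ of $p_i$.

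The surface is \emph{admissible} if it has a neck system with all $s_i\in(\ell/2,2\ell)$, and all $\ell_k\in(\ell'/2,2\ell')$.

\begin{lem}\label{lem:admissible}
An admissible surface has the following properties.
\begin{enumerate}
\item It has exactly $N$ points over each point of $\Sigma$ outside a set of measure $O(\ell^2)$.
\item If $\gamma$ is a non-contractible simple loop and $\pi(\gamma)$ has diameter less than $3\ell$, then for some $i$ the loop $\gamma$ is homologous to $\gamma_i$ and $\pi(\gamma)$ is within $o(1)$ of $p_i$.
\item If the cut is enlarged to a cut $G'$ with finite image, then $G'$ is not essential and $\theta(S\setminus P_{G'})=O(\ell^2)$.
\end{enumerate}
\end{lem}
\begin{proof}
\emph{Sheets.} For $k\geq2$, choose $E_k$ with $\size(E_k)\leq2\ell'$ and $e_k(E_k)\leq1/(50N)$. Put $Q_{k+1}=E_k\setminus\bigcup_{j>k}E_j$ for $k\geq1$, and let $Q_1$ be the rest of $S$. Over a set of measure at least $4/5$, the only point of $Q_k$ is the $k$-th point.

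The images of all the boundaries lie in finitely many disjoint discs of total diameter $O(\ell)$. Off these discs, $\pi|_{Q_k}$ has constant mod 2 degree, which must be odd. Since $\theta(S)<N+\ell^2$, we get $\theta(Q_k)=1+O(\ell^2)$, and (1) follows.

Take two regular values of $\pi$ off the discs, over each of which every $Q_k$ has one point. Join them by a generic path avoiding the discs. Over this path each $Q_k$ contains an arc joining its two points. These arcs are disjoint in the vertical strip over the path, so they preserve the order of their endpoints. Thus $Q_k$ contains the $k$-th point outside a set of measure $O(\ell^2)$.

If $\size(E)=O(\ell)$, then exactly one of $Q_k\cap E$ and $Q_k\setminus E$ has odd degree, and the other has $\theta=O(\ell^2)$. In the first case we say that $E$ \emph{contains sheet $k$}. The half $E_1$ contains sheet 2, and the other half contains sheet 1. Moreover:
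\begin{equation}\label{eq:P}
\text{if $\size(E)\leq\ell'/4$ and $E$ contains neither sheet 1 nor sheet 2, then $\theta(E)=O(\ell^2)$.}
\end{equation}
Indeed, if $k+1\geq3$ were the first sheet contained in $E$, we would have $e_k(E)=O(\ell^2)$, and so $\ell_k<\ell'/2$.

\emph{No long tubes.} Let $\gamma$ be a simple loop, transverse to the $\gamma_i$, whose image has diameter less than $3\ell$. Fix $\rho\in(0,1/(4g))$, and call $\gamma_i$ \emph{far} if $\dist(p_i,\pi(\gamma))>\rho$. At most one $\gamma_i$ is not far. Let $R$ be a component of $S\setminus(\gamma\cup\bigcup\gamma_i)$ adjacent to a far $\gamma_i$. We claim that, for small $\ell$, $R$ contains sheet 1 or sheet 2.

The component $R$ lies in one half. We may assume that $\gamma$ meets this half. For a regular value $s\in(\rho/2,\rho)$, let $C_j$ be the component of the preimage of $B_s(p_j)$ in this half that is adjacent to $\gamma_j$. At least one $C_j$ misses $\gamma$ and lies in $R$. Among these, choose one that is innermost as seen from $\gamma$. Since the half is planar, the boundary circle of $C_j$ that faces $\gamma$ is parallel to $\gamma_j$. So its image has length at least $\ell/2$. Integrating in $s$ by the coarea formula gives $\theta(R)\geq c\rho\ell$. The claim now follows from \eqref{eq:P}.

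Consequently, in each half, all the far $\gamma_i$ are adjacent to one and the same component, namely the one that contains sheet 1 or sheet 2.

\emph{Proof of (2).} If all the $\gamma_i$ are far, it follows that $\gamma$ bounds a disc. Otherwise let $\gamma_i$ be the one that is not far, and cut $S$ along the others. In the resulting planar surface, $\gamma$ either has all the boundary curves on one side, or separates them as $\gamma_i$ does. So $\gamma$ is contractible or homologous to $\gamma_i$. As $\rho$ is arbitrary, (2) follows.

\emph{Proof of (3).} By (2) and $s_i>\ell/2$, the cut $G'$ is not essential. Let $D$ be a component of $S\setminus P_{G'}$, slightly thickened to a disc. If $D$ contained sheet 1 or sheet 2, then the above argument with $\gamma=\partial D$ would place a far $\gamma_i$ inside $D$, which is impossible. By \eqref{eq:P}, $D$ contains no sheet. So each $Q_k\cap P_{G'}$ has odd degree, and $\theta(P_{G'})\geq N-O(\ell^2)$.
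\end{proof}

\subsection{The intersection number}
To an admissible surface we assign
$$\Theta=\big((s_i/\ell)_i,\ (\ell_k/\ell')_k,\ (p_i)_i\big).$$
When $g=1$, the curves $c_0$ and $c_2$ are homologous, and we take $\Theta$ modulo the exchange of the labels $0$ and $1$. By Lemma \ref{lem:admissible}(2), $\Theta$ is independent of the neck system up to $o(1)$. Let $\cN$ be the compact submanifold of the target given by
$$s_i=\ell,\qquad \ell_k=\ell',\qquad \dist(p_0,p_i)=i\pi/g\quad(1\leq i\leq g).$$
Its codimension is $(g+1)+(N-2)+(g+1)=N+2g$.

As long as the cut is fixed, $s_i$ and $\ell_k$ vary continuously with $u$, and neck systems persist. To see this, transport regions by diffeomorphisms of $S$ close to the identity that match the preimages of most regular values. When the cut is enlarged and only $O(\ell^2)$ of the mean multiplicity is lost, $\Theta$ changes by $o(1)$. Indeed, curves can be pushed off the discarded discs, whose frontiers are mapped to points.

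By Lemma \ref{lem:admissible}(1) and (3), every change of cut to or from an admissible surface is of this kind. So, in any family, the parameters with $\Theta$ near $\cN$ have a compact neighborhood of admissible parameters. On it, $\Theta$ is within $o(1)$ of a continuous map. The mod 2 intersection number of this map with $\cN$ is thus defined for $(N+2g)$-chains whose boundary has no admissible member. It vanishes on boundaries. By (1), it also vanishes on chains of mean multiplicity less than $N-\eta'$. It remains to show that it equals 1 on $\mathfrak a_z$.

\subsection{The computation}
Take a member of $\mathfrak a_z$ with $\Theta$ near $\cN$. Let $I_j\subset\Sigma$ be the arc over which $c_j$ lies. The curve $\gamma_i$ meets $c_{2i-1}$ and $c_{2i+1}$, so $p_i$ is within $O(\ell)$ of both $I_{2i-1}$ and $I_{2i+1}$. The points $p_i$ are far apart, and the arcs lie in cyclic order on a circle of latitude. Hence each $I_{2i}$ has length $O(\ell)$ and is close to $p_i$. Since $p_0$ and $p_g$ are almost antipodal, the circle is close to the equator. So $y$ lies on the $j$-th of the $N-1$ leaves, for some $j$. By Lemma \ref{lem:admissible}(1), all $\rho_k=O(\ell)$.

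Over the complement of small discs about the $p_i$, the surface has exactly two components, and $E_1$ is one of them. If $j\geq2$, the first and second points lie in the same component over almost all of at least one hemisphere. This contradicts $e_1(E_1)<1/10$. So $j=1$.

We choose the sign of $f_1$ so that, for $j=1$, the loops $c_{2i}$ are necks joining the lowest two sheets. They then bound a neck system, with $p_i\in I_{2i}$. Moreover $s_i$ is $(1+o(1))$ times the length of $I_{2i}$. We also have $\ell_k=(2+o(1))\rho_{k-1}$ in the admissible range. For the upper bound, cut along the corresponding neck. For the lower bound, note that discs of smaller total diameter miss some great circle through the hole. Along that circle the two adjacent sheets stay connected.

So, up to $o(1)$, the condition $\Theta\in\cN$ determines the $\rho_k$ and the lengths of the even arcs. It forces the circle to be the equator, and it places $I_{2i}$ at longitude $i\pi/g$. This is a single transverse solution. The intersection number is 1, and Proposition \ref{prop:link} is proved. \qed

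\section{Proof of Theorem \ref{thm:comparison}}\label{sect:comparison}

\subsection{Results from min-max theory}
A surface $\partial\Omega$ determines a \emph{pair} $(V,\Omega)$, where $V$ is its varifold. Pairs of bounded mass have compact closure. For $h\in C^\infty(S^3)$, put $\cA^h(V,\Omega)=\|V\|(S^3)-\int_\Omega h$.

A surface is \emph{$(\epsilon,\delta)$-almost minimizing} in an open set if no isotopy supported there lowers $\cA^h$ by $\epsilon$ while never raising it by more than $\delta$. A \emph{$K$-chain} is a collection of $K$ concentric annuli, in which each outer radius is less than a quarter of the preceding inner radius. Fix $K$. A sequence of surfaces is \emph{critical} if:
\begin{itemize}
\item it converges to an $\cA^h$-stationary pair, and
\item there are $\epsilon_j,\delta_j\to0$ such that, for each sufficiently small $K$-chain and all large $j$, the $j$-th surface is $(\epsilon_j,\delta_j)$-almost minimizing in one of its annuli.
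\end{itemize}
When $h=0$, we allow the $j$-th surface to be almost minimizing for a metric $\bg^j$, where $\bg^j\to\bg$ smoothly.

\begin{thm}\label{thm:known}
The following hold for smooth closed embedded surfaces in $S^3$ of total genus at most $g$.
\begin{enumerate}
\item \cite{CD03,DP10,Ket19,WZ23} Let $h=0$. The limit $(V,\Omega)$ of a critical sequence has $V\in\cW$, and $\partial\Omega$ is the sum of the components of odd multiplicity. Along a subsequence, each simple loop in $\spt V$ has a non-zero multiple that is homotopic, in any given neighborhood of $\spt V$, to a loop in the $j$-th surface.
\item \cite[\S\S3--7]{WZ23} Let $\bg$ be bumpy, and fix $b$. There are $h$ and $\epsilon_k\to0$ with the following property. Suppose that, along a subsequence, limits of critical sequences for $\cA^{\epsilon_kh}$ have values tending to $L\in(0,b)$. Then some member of $\cW_L$ has multiplicity one on all its unstable components.
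\item \cite[\S7]{CD03} Minimize area among the isotopies of a given surface that are supported in an open set and never raise area by more than $\delta>0$. Then a minimizing sequence subconverges in that set to a smooth minimal surface with integer multiplicities.
\end{enumerate}
\end{thm}

\begin{rmk}
In the references, (1) and (2) are stated for min-max sequences. They are proved by extracting a critical sequence, and then using only the properties above; see also the appendix of \cite{CGK18}. The references use a fixed metric. Varying it in (1) does not affect the proofs. Each surface enters through the minimization problem (3) in its own metric, and one passes to the limit using curvature estimates for stable surfaces, which are uniform.
\end{rmk}

Theorem \ref{thm:known} also holds for cut surfaces, with the loops in (1) coming from $S$ by way of $\bar u$. Indeed, a body $P$ has finite area. So there are tiny balls about its singular points, whose boundaries meet $P$ transversally in circles that bound discs of arbitrarily small total area. Shrink the balls radially, and then contract the circles across the discs, innermost first, as in \cite[\S3]{MSY82}. This isotopy is supported near the balls and raises area as little as we like. Along it, $P$ converges as a pair to a smooth surface $\hat P$ of total genus at most $g$, obtained by capping off the circles. Any isotopy of $\hat P$ can therefore be imitated on $P$, with arbitrarily small error.

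\subsection{Deformation lemmas}
Fix a bound $d$ for the dimensions of parameter spaces. Let $K=K(d)$ be the constant in Pitts' combinatorial lemma \cite[Proposition 4.9]{Pit81}.

\begin{lem}\label{lem:D}
Let $\sP$ be a class of cut surfaces. Let $\cB$ be a compact set of pairs that contains no limit of a critical sequence in $\sP$. For each $\sigma>0$ there is $\epsilon>0$ with the following property.

Take a family over a simplex, with constant cut, whose members stay in $\sP$ when points are moved by less than $\sigma$. For every $\delta>0$ there is a continuous family of isotopies, moving points and pairs by less than $\sigma$, along which $\cA^h$ never rises by more than $\delta$, and at whose end $\cA^h$ has dropped by $\epsilon$ for all members that started in $\cB$. If $h=0$, the same $\epsilon$ works for all metrics near $\bg$.
\end{lem}
\begin{proof}
Stationary pairs in $\cB$ have uniformly small mass in small balls. So isotopies in sufficiently small annuli that barely raise $\cA^h$ move nearby pairs very little.

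There are $\epsilon_1>0$ and a neighborhood of the stationary pairs in $\cB$ with the following property. Each member of $\sP$ in this neighborhood has a small $K$-chain, in no annulus of which it is $(\epsilon_1,\delta)$-almost minimizing, for any $\delta>0$. Otherwise, a diagonal argument over a countable dense set of chains would give a critical sequence with limit in $\cB$. For $h=0$, the same argument makes this uniform over nearby metrics.

By a partition of unity, choose vector fields that depend continuously on the pair, vanish near the stationary pairs, and have negative first variation wherever they are non-zero. Choose them to be non-zero on all of $\cB$ outside a smaller neighborhood of the stationary pairs. Flow for a short time. This lowers $\cA^h$ by a fixed amount on that part of $\cB$.

For each remaining member, the isotopies in its $K$ annuli also work for nearby parameters. Take a fine cover of these parameters. By Pitts' lemma, we can select one annulus for each set of the cover so that overlapping sets receive disjoint annuli. Run the selected isotopies simultaneously, with cut-offs in time.
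\end{proof}

A deformation is \emph{$\sigma$-small} if its bodies over $x$ stay within $\sigma$ of the union of the initial bodies over an arbitrarily small prescribed neighborhood of $x$. We say that it can be chosen \emph{without raising area} if, for every continuous function $\beta$ on $X$ that exceeds the initial area, it can be chosen with area less than $\beta$ throughout. Any isotopy given over a closed simplex extends to the rest of $X$ by a cut-off in time on a thin neighborhood. By upper semicontinuity, this preserves such bounds.

\begin{lem}\label{lem:wall}
Let $W\x[0,1]$ be a collar of a closed embedded surface $W$, possibly disconnected. There is $a_0>0$, uniform over nearby metrics, with the following property. Suppose that, over a compact set $Y\subset X$, the members of a family have area less than $a_0$ in the collar. Then we can deform the family near $Y$, without raising area, so that each body over $Y$ lies arbitrarily close to a single component of the complement of some $W\x\{s\}$. Points outside the collar move arbitrarily little.
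\end{lem}
\begin{proof}
Choose $d+1$ disjoint subcollars. Apply Theorem \ref{thm:known}(3) to one member in one subcollar. If $a_0$ is small, then by monotonicity the limit avoids the middle of the subcollar. So some isotopy, raising area arbitrarily little, makes the area in the middle arbitrarily small. The same isotopy works for all nearby parameters.

Triangulate $X$ finely, and cover it by neighborhoods of barycenters, so that those belonging to simplices of the same dimension $k$ are disjoint. Over those that meet $Y$, use the isotopies in the $k$-th subcollar, with cut-offs in time. The areas in the subcollars and in the remainder are upper semicontinuous. They therefore have continuous strict upper bounds with sum less than $\beta$, and each bound can be preserved separately.

By the coarea formula, every member over $Y$ now meets some $W\x\{s\}$ in arbitrarily short curves. Cut along these curves using Lemma \ref{lem:cut}, and recall that $P_G$ is connected.
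\end{proof}

\begin{prop}\label{prop:F}
Let $L,\sigma>0$. Let $\sP$ be a class of cut surfaces, and let $\cK\subset\cW_L$ be a compact set containing all limits of mass $L$ of critical sequences in $\sP$, for $h=0$. There is $\epsilon>0$ such that the following holds for all metrics near $\bg$.

Take a family of area less than $L+\epsilon$, whose non-empty members stay in $\sP$ under $\sigma$-small deformations. It has a $\sigma$-small deformation, without raising area, after which every member of area at least $L-\epsilon$ is within $\sigma$ of some $V\in\cK$ with connected support. The closeness holds as varifolds, as mod 2 cycles, and in Hausdorff distance.
\end{prop}
\begin{proof}
We first arrange that these members are within $\sigma'\ll\sigma$ of $\cK$, as varifolds and cycles. Let $\sigma_k=3^{k-d}\sigma'$. Let $\cB$ consist of the pairs with mass close to $L$ and distance at least $\sigma_0/2$ from $\cK$. A diagonal argument shows that Lemma \ref{lem:D} applies to $\cB$. Use it with displacement less than $\sigma_0/(10d+10)$, and let $\epsilon$ be much smaller than both $\sigma_0$ and the resulting drop.

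We show by induction on $k$ that, over the $k$-skeleton, each member can be made to have area less than $L-(d+2-k)\epsilon$ or to lie within $\sigma_k$ of $\cK$. Over a closed $k$-simplex, use the cut of its interior. Near the boundary the required alternative already holds, with room to spare. Indeed, enlarging the cut either brings the area below the threshold or removes only $O(\epsilon)$ of it. Apply Lemma \ref{lem:D}, with a cut-off near the boundary and with $\delta$ tiny, and extend to the higher simplices. This completes the induction.

Next, for $V\in\cK$ let $W$ be the boundary of a thin tubular neighborhood of $\spt V$, with a collar disjoint from $\spt V$. Finitely many such collars suffice for all of $\cK$. We choose them before $\sigma'$. The members of high area then have arbitrarily small area in the appropriate collar. Apply Lemma \ref{lem:wall} for each collar in turn. Afterwards, a body of area at least $L-\epsilon$ lies near a single component of $\spt V$, and that component must carry almost all the mass of $V$. So $\spt V$ is connected, and the proposition follows.
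\end{proof}

Unless stated otherwise, we take $\sP$ to be all cut surfaces and $\cK=\cW_L$.

Call a metric \emph{generic} if it is bumpy and the areas of its minimal surfaces are linearly independent over $\Q$. Such metrics are dense \cite{Whi91,MN21}. For them, $\cW_L$ has at most one element, and it is non-empty for only finitely many $L$ in any bounded range.

\begin{lem}\label{lem:generic}
Let $\bg$ be generic, and let $b>L>0$. Suppose that $\cW_L$ contains no relevant varifold. Then, for small $\gamma>0$, the map $\sH^{L,L+\gamma}_k\to\sH^{L,b}_k$ for the setting $(\bg,S^3,\emptyset)$ is zero for $k\leq d$.
\end{lem}
\begin{proof}
If $\cW_L$ has no member with connected support, use Proposition \ref{prop:F}.

Suppose that $\cW_L=\{m\Gamma\}$, with $m\geq2$ and $\Gamma$ unstable. By Theorem \ref{thm:known}(2), for small $\gamma$ and large $k$, no critical sequence for $\cA^{\epsilon_kh}$ has limiting value within $4\gamma$ of $L$. Over a simplex we can choose $\Omega$ continuously. Repeated use of Lemma \ref{lem:D} then lowers $\cA^{\epsilon_kh}$ across this interval. Do this by induction over the skeleta, as in the last proof. Since $\cA^{\epsilon_kh}$ differs from area by much less than $\gamma$, the area stays below $b$ and ends below $L$.

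There remains the case $\cW_L=\{\Gamma\}$ with $\genus(\Gamma)<g$. By Proposition \ref{prop:F}, we may represent the given class by a chain whose members are all parts of bodies very close to $\Gamma$. By the constancy theorem, each member is either close to $\Gamma$ or has tiny area.

\emph{Lowering the boundary.} Let $n$ be the index of $\Gamma$. The local min-max theorem \cite[Theorem 6.1]{MN21} gives diffeomorphisms $F_v$, for $v$ in the closed unit $n$-ball, with $F_0=\mathrm{id}$, and a constant $c>0$ with the following property. For every cycle $P$ close to $\Gamma$, the function $v\mapsto\area(F_vP)$ is concave, has maximum at least $L$, and is less than $L-c$ for $|v|=1$. Its maximum is less than $b$ if $P$ is close enough.

Let $P$ be a member of the boundary of our chain that is close to $\Gamma$. Then $\{v:\area(F_vP)\geq L\}$ is a non-empty compact convex set that misses $0$. Hence some vector has negative inner product with all of it. This condition on the vector is convex, and it persists for nearby parameters. By a partition of unity we obtain a continuous map $v(x)$ on the chain, which on these members is a unit vector satisfying the condition. Along $F_{sv(x)}$, $s\in[0,1]$, the area on the boundary stays below $L$ and ends below $L-c$. (If $n=0$, there are no such boundary members.)

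\emph{Cutting.} Given $\rho>0$, we claim that a body $P$ close enough to $\Gamma$ has a further cut of length less than $\rho$ that reduces its area below $\rho$.

Triangulate $\Gamma$ finely. As $P\to\Gamma$, the number of points of $P$ on the normal segments tends to 1 in $L^1$. Also, the tangent planes converge in the mean. So, after a small generic displacement of the triangulation, the normal segment at each vertex meets $P$ once. The normal wall over each edge meets $P$ transversally, in one short arc and in circles of tiny total length.

The arcs form a copy in $S$ of the 1-skeleton, with the same ribbon structure. If the loop around some triangle is non-contractible, cut along it. Otherwise each such loop bounds a disc. As $S$ is not homeomorphic to $\Gamma$, one of these discs contains the whole graph. Cut along its boundary and along all the circles. The new body lies over a single triangle. This proves the claim.

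Finally, apply Lemma \ref{lem:cut} to the original chain, and compose with $F_{v(x)}$. For small $\rho$, the area stays below $b$ everywhere and below $L-c/2$ on the boundary. At the end it is small everywhere.
\end{proof}

\begin{lem}\label{lem:enlarge}
For small $\sigma$, replacing $M$ and the regions of the traps by their $\sigma$-neighborhoods does not change $\sH_*^{a,b}(\bM)$.
\end{lem}
\begin{proof}
We enlarge one region $U$ at a time. Let $d_U$ be the signed distance to $\partial U$, and let $s<0$ be small. Let $f=\exp(-1/(d_U-s))$ where $d_U>s$, and let $f=0$ elsewhere. By strict mean convexity, near $\overline U$ the Hessian of $f$ has nonnegative trace on every 2-plane (compare \cite{Whi10}).

Consider a simplex whose bodies lie in the enlarged $U$ and in some other regions $U_1,\dots,U_k$. Choose similar functions $f_i$ that vanish on these bodies but not on $\partial U_i$. For large $\lambda$, the downward gradient flow of $f+\lambda\sum f_i$ keeps the bodies in all these regions. It does not increase the area of any part of them. Since the boundaries are in general position, it eventually brings them into $U$. Bodies already in $U$ stay there. Applying this by induction over the skeleta, to cycles and to chains that they bound, proves the lemma.
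\end{proof}

\subsection{Proof of the theorem}
Fix a degree, and let $d$ exceed it by 2. Consider the exact sequences relating the mapping cones for the intervals $[a,a']$, $[a',b]$ and $[a,b]$. They show that it suffices to prove the isomorphism, in degrees less than $d$, for all intervals contained in a small neighborhood of each $L\in[a,b]$.

For $L=0$ all the groups vanish. Indeed, by the systolic inequality \cite{Gro83}, a body of small area contains a short non-contractible loop. So we can apply Lemmas \ref{lem:cut} and \ref{lem:enlarge}.

Let $L>0$. Consider the compact set of those $m\Gamma\in\cW_L$ with $\Gamma$ connected and contained in $M$. By the maximum principle and the compactness theorem, each of the following conditions on $\Gamma$ is open and closed: lying in a given mean convex region, being trapped by a given trap, being a leaf of a given inflection shell, and belonging to $\cO_j$. So the hypotheses split this set into finitely many compact \emph{pieces}, of the following kinds:
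\begin{enumerate}
\item[(a)] for each $j$, the varifolds with $\Gamma\in\cO_j$;
\item[(b)] pieces trapped by a single trap;
\item[(c)] pieces consisting of multiples of leaves of a single inflection shell;
\item[(d)] one piece with no relevant member.
\end{enumerate}
For $\bM_j$ there are only the $j$-th piece of kind (a) and pieces of kind (b).

Choose $\sigma$ so small that the $10\sigma$-neighborhood of each such $\Gamma$ has these properties.
\begin{itemize}
\item It contains no support from another piece.
\item It lies in each of our regions that comes within $10\sigma$ of every point of $\Gamma$.
\item The class $\phi$ of such a region vanishes on it, if $\phi$ vanishes on $\Gamma$.
\item If $\Gamma\in\cO_j$, it lies in the part of $M_j$ where $\bg_j=\bg$.
\end{itemize}
Take $\epsilon$ from Proposition \ref{prop:F}. We may now assume that $L-\epsilon<a<b<L+\epsilon$. By Lemma \ref{lem:enlarge}, we may use $\sigma$-small deformations freely.

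Say that a chain is \emph{near} a piece $\cK$ if, over each simplex, its bodies lie within $2\sigma$ of the support of one member of $\cK$. Given a chain $e$, deform it by Proposition \ref{prop:F} and subdivide finely. Let $e_\cK$ be the sum of the simplices containing a member that has area at least $L-\epsilon$ and is $\sigma$-close to $\cK$. Then $e_\cK$ is near $\cK$. Simplices belonging to different pieces meet only in faces of area less than $L-\epsilon$. It follows that:
\begin{enumerate}
\item[(i)] Every class is a sum of cycles, each near one piece.
\item[(ii)] If $\partial e=z+z'$ modulo $\sC^a$, and $z$ is near $\cK$, then $e_\cK$ gives a homology from $z$ to $z'_\cK$ within $10\sigma$ of the supports in $\cK$. Passing from $z'$ to $z'_\cK$ does not raise area.
\end{enumerate}
Both statements also hold when area is measured in any metric close enough to $\bg$.

\emph{A cycle near a piece of kind (b) is trivial.} Its bodies lie in the region of the trap $(U,\phi)$. The class $\bar u^*\phi$ is locally constant on the non-empty members. So, after discarding trapped simplices, we may assume that it vanishes. Let $\sP$ consist of the cut surfaces in $U$ with $\bar u^*\phi=0$. By the last statement of Theorem \ref{thm:known}(1), $\phi$ vanishes on the support of any limit of a critical sequence in $\sP$. No such support is near our piece. After decreasing $\epsilon$, Proposition \ref{prop:F} for this class $\sP$ lowers the whole cycle below $a$.

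\emph{A cycle $z$ near a piece $\cK$ of kind (c) or (d) is trivial.} There are generic metrics $\bg'\to\bg$ which have no relevant varifold of mass in $[a,b]$ supported within $10\sigma$ of a support in $\cK$. For kind (d), any generic metrics will do once $\sigma$ and $\epsilon$ are small, because a limit of relevant varifolds is relevant. For kind (c), first multiply the metric on the shell by $e^{\mu t}$, with $\mu>0$ small. All the leaves then have $H>0$, so the shell contains no minimal surface, and this persists under perturbation.

Choose $a'\in(L-\epsilon,a)$ and $b'<b$ so that $z$ has area less than $b'$ and $\partial z$ has area less than $a'$. Fix $\bg'$ so close to $\bg$ that these bounds also hold for $\bg'$, and that $\bg'$-area less than $a'$ or $b'$ implies $\bg$-area less than $a$ or $b$ respectively. From now on measure area with $\bg'$.

Consider the cycles near $\cK$ that are homologous to $z$ in $\sC^{b'}/\sC^{a'}$. Let $L'$ be the infimum of their maximal areas. Suppose that $L'\geq a'$, and take such a cycle with maximal area very close to $L'$. If the varifold in $\cW_{L'}$ for $\bg'$ is relevant, then it is not near $\cK$, and Proposition \ref{prop:F} lowers the cycle below $L'$. In every other case Lemma \ref{lem:generic} does so, possibly by a homology that wanders far from $\cK$. By (ii), we can replace the result with a homologous cycle near $\cK$, still of area less than $L'$. This contradicts the definition of $L'$. So $L'<a'$, and $z$ is trivial.

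\emph{Conclusion.} By (i), every class in $\sH_*^{a,b}(\bM)$ is a sum of cycles near pieces of kind (a). These are cycles for the settings $\bM_j$. This proves surjectivity.

In the same way, every class in $\sH_*^{a,b}(\bM_j)$ is represented by a cycle $z_j$ near the $j$-th piece $\cK_j$. Suppose that $\partial e=\sum z_j+z'$ modulo $\sC^a$, where $z'$ is trapped by $\sR$. No member of $\cO_j$ is trapped by $\sR$. By the choice of $\sigma$, neither $z'$ nor any $z_i$ with $i\neq j$ contributes to the part near $\cK_j$. By (ii), $z_j$ is a boundary in $\bM_j$. This proves injectivity, and completes the proof of Theorem \ref{thm:comparison}. \qed

\end{document}
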